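\documentclass[10pt, a4paper, reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{mainlemma}[theorem]{Main Lemma}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Kf}{K_{\mathrm{fine}}}
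\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\mdim}{mdim}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\emptyset}{\varnothing}
\renewcommand{\setminus}{\smallsetminus}

\begin{document}

\title{Generic Linear Cocycles and Mean Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bochi proved that, over a minimal homeomorphism of a finite-dimensional compact space, the Oseledets splitting of a generic linear cocycle is the finest dominated splitting, for all invariant measures at once. We determine the minimal homeomorphisms for which this holds. They are those with the small boundary property or, equivalently in the metrizable case, those of zero mean dimension. Over every other minimal base the opposite happens: for an open and dense set of cocycles, the gaps between Lyapunov exponents that are not forced by domination can be given arbitrary small values, independently and exactly, by choosing the ergodic measure. This answers a question of Avila and Bochi.
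\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the result}

Throughout the paper, $T$ is a homeomorphism of a compact Hausdorff space $X$, and $\E$ is a real vector bundle over $X$ of constant dimension $d$, equipped with a Riemannian metric. We write $\Aut(\E,T)$ for the space of continuous families of linear isomorphisms $A(x)\colon \E(x)\to\E(Tx)$, with the distance
$$
\|A-B\| := \sup_{x\in X}\|A(x)-B(x)\| \, .
$$
It is an open subset of a Banach space. Its elements are called \emph{automorphisms}, or \emph{linear cocycles} if $\E$ is trivial. We put $A^n(x):=A(T^{n-1}x)\cdots A(x)$.

An $A$-invariant splitting $\E=\E_1\oplus\dots\oplus\E_k$ into nonzero subbundles is \emph{dominated} if there is $n\ge 1$ such that $\|A^n(x)v\|>2\|A^n(x)v'\|$ for all $x$, all $i<k$, and all unit vectors $v\in\E_i(x)$, $v'\in\E_{i+1}(x)$. Among these splittings there is a \emph{finest} one, which refines all the others and may be trivial ($k=1$); see \cite[Appendix~B]{BDV}. The numbers $\dim(\E_1\oplus\dots\oplus\E_i)$, $1\le i<k$, associated with the finest dominated splitting are the \emph{indices of domination} of $A$. The remaining elements of $\{1,\dots,d-1\}$ are called \emph{free indices}, and form a set $J(A)$.

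\medskip

Let $\cR$ be the set of automorphisms whose Oseledets splitting equals the finest dominated splitting almost everywhere, with respect to every $T$-invariant probability measure. Bochi \cite{B} proved that $\cR$ is residual if $T$ is minimal and $X$ embeds in a euclidean space. The case of $\SL(2,\R)$-cocycles is due to Avila and Bochi \cite{AB}, and the analogous statement for one fixed measure to Bochi and Viana \cite{BV}. Both \cite{AB} and \cite{B} ask whether the hypothesis on the dimension of $X$ is needed. We show that it cannot be dropped, and we find the exact condition that should replace it.

A Borel set has \emph{zero probability} if it is null for every invariant probability measure. (All measures in this paper are regular.) The map $T$ has the \emph{small boundary property} if the open sets whose boundaries have zero probability form a basis of the topology \cite{SW,LW}. For a minimal homeomorphism of a compact metrizable space,
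\begin{equation}\label{e.mdim}
\text{$T$ has the small boundary property} \iff \mdim(T)=0 \, ,
\end{equation}
where $\mdim$ is Gromov's mean dimension; see \cite[Thm.~5.4]{LW} and \cite[Thm.~6.2]{L}. The mean dimension vanishes if $X$ has finite dimension, and also if $T$ has finite topological entropy. Minimal homeomorphisms of positive mean dimension were constructed in \cite{LW}.

\medskip

For an ergodic measure $\nu$, let $\chi_1(A,\nu)\ge\dots\ge\chi_d(A,\nu)$ be the Lyapunov exponents of $A$. The inequality $\chi_j\ge\chi_{j+1}$ is strict when $j$ is an index of domination. We collect the other gaps in the set
$$
\Gamma(A):=\Big\{ \big(\chi_j(A,\nu)-\chi_{j+1}(A,\nu)\big)_{j\in J(A)} \; ; \; \nu \text{ ergodic} \Big\}\subset[0,\infty)^{J(A)} \, .
$$
If $A\in\cR$ then $\Gamma(A)=\{0\}$. We call $A$ \emph{flexible} if $\Gamma(A)$ contains a cube $[0,\rho]^{J(A)}$ with $\rho>0$.

\begin{maintheorem}\label{t.main}
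Let $T$ be a minimal homeomorphism of a compact Hausdorff space $X$, and let $\E$ be a vector bundle over $X$.
\begin{enumerate}
\item[(a)] If $T$ has the small boundary property, then $\cR$ is residual in $\Aut(\E,T)$.
\item[(b)] If $T$ does not have the small boundary property, then every $A\in\Aut(\E,T)$ belongs to the closure of an open set of flexible automorphisms $B$ with $J(B)=J(A)$. In particular, the flexible automorphisms contain an open and dense set.
\end{enumerate}
\end{maintheorem}

Part (a) is within reach of the arguments of \cite{AB,B}, where finite dimension serves only to produce small boundaries. The main contribution of this paper is part~(b).

\subsection{The Oseledets splitting of a generic automorphism}

The two alternatives in the theorem exclude each other as soon as $d\ge 2$. Thus the validity of Bochi's conclusion does not depend on the bundle:

\begin{corollary}\label{c.iff}
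Suppose that $T$ is minimal, $d\ge2$, and $\Aut(\E,T)\neq\emptyset$. The following are equivalent:
\begin{enumerate}
\item $\cR$ is residual;
\item $\cR$ is dense;
\item $T$ has the small boundary property.
\end{enumerate}
If $X$ is metrizable, they are also equivalent to $\mdim(T)=0$.
\end{corollary}

When these conditions fail, the generic automorphism displays every pattern of multiplicities that domination allows. Indeed, if $A$ is flexible and $I$ is any subset of $J(A)$, then some ergodic measure satisfies $\chi_j=\chi_{j+1}$ for $j\in I$ and for no other $j$. For $I=\emptyset$ this is a measure with simple spectrum. Outside a nowhere dense set, therefore, an automorphism belongs to $\cR$ only for the trivial reason that it has a dominated splitting into line bundles.

\subsection{Applications}

In the setting of \cite{AB}, the theorem reads as follows.

\begin{corollary}\label{c.SL2}
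Let $T$ be a minimal homeomorphism of a compact metrizable space $X$.
\begin{enumerate}
\item[(a)] If $\mdim(T)=0$, a generic $A\in C(X,\SL(2,\R))$ is uniformly hyperbolic or has uniform subexponential growth.
\item[(b)] If $\mdim(T)>0$, then uniform subexponential growth is nowhere dense in $C(X,\SL(2,\R))$. Moreover, each cocycle that is not uniformly hyperbolic is in the closure of an open set of cocycles that are not uniformly hyperbolic, and whose top exponents with respect to ergodic measures fill an interval $[0,\rho]$ with $\rho>0$.
\end{enumerate}
\end{corollary}

The theorem also bears on the problem, raised in \cite[\S 1.3]{B}, of approximating automorphisms by dominated ones.

\begin{corollary}\label{c.domination}
If $T$ is minimal and does not have the small boundary property, then the set of automorphisms without nontrivial dominated splitting is the closure of its interior. This interior meets every connected component of $\Aut(\E,T)$.
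\end{corollary}

\subsection{Comments on the proof and organization of the paper}

The perturbation in part~(b) is made in two steps.

The first step makes $A$ almost conformal inside each bundle of its finest dominated splitting, with respect to one well-chosen measure. It follows the method of \cite{BV,AB,B} and uses two lemmas of \cite{B}. The Main Lemma of that paper reduces the distortion along a long orbit segment by a fixed factor, and we need to remove the distortion altogether. The same step proves part~(a).

The second step turns the failure of the small boundary property into a control mechanism. We construct one continuous perturbation $u$ with the following property: for any feedback rule, there is an invariant measure along which $u$ obeys the rule with a definite frequency, and vanishes at almost all other times. The rule may be chosen after $u$, and this is why the outcome survives further perturbations. The construction uses Baire arguments about zero sets, in the spirit of \cite{L,GLT}. It also uses a version of the dynamical Voronoi tilings of \cite{GLT}, which is close to the uniform Rokhlin property of \cite{N}.

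We apply the control on a flag bundle, where the Lyapunov exponents become integrals of continuous functions, as in \cite{BBD1}. Exact values are obtained by feeding back the accumulated error, a device familiar in control theory. Robust existence of zero averages was obtained by other means, for bases with some expansion, in \cite{BBD2}.

\medskip

Section~\ref{s.initial} collects preliminaries, reduces part~(a) to Proposition~\ref{p.conformal}, and derives the corollaries. Section~\ref{s.conformal} proves that proposition. Section~\ref{s.control} constructs the control, and Section~\ref{s.gaps} proves part~(b). Results of \cite{B} are numbered as in the arXiv version.

\section{Initial considerations}\label{s.initial}

\subsection{Measures of closed sets}

Let $\cM(T)$ be the set of $T$-invariant probability measures, which is convex and weak-star compact. If $Z$ is closed, the function $\nu\mapsto\nu(Z)$ is affine and upper semicontinuous.

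\begin{lemma}\label{l.nbhd}
Let $\cN\subset\cM(T)$ be compact, $Z\subset X$ closed, $\phi\colon X\to\R$ continuous, and $b\in\R$. Suppose that $\nu(Z)-\int\phi\,d\nu<b$ for all $\nu\in\cN$. Then there is an open set $W\supset Z$ such that $\nu(\overline W)-\int\phi\,d\nu<b$ for all $\nu\in\cN$.
\end{lemma}

\begin{proof}
By regularity, each $\nu\in\cN$ satisfies the required inequality for some open set $W_\nu\supset Z$. By semicontinuity, so do the measures near $\nu$. Cover $\cN$ by finitely many such neighborhoods and intersect the corresponding sets $W_\nu$.
\end{proof}

\subsection{Distortion}

We use the notation of \cite[\S 2]{B}. Let $L$ be an isomorphism between $d$-dimensional inner product spaces, and let $\lambda_1(L)\ge\dots\ge\lambda_d(L)$ be the logarithms of its singular values. Put $\m(L):=\|L^{-1}\|^{-1}$, $\sigma_0:=0$, and
\begin{align*}
\sigma_j &:= \lambda_1+\dots+\lambda_j \, , &
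\gamma_j &:= \frac{\lambda_j-\lambda_{j+1}}{2}=\sigma_j-\frac{\sigma_{j-1}+\sigma_{j+1}}{2} \, ,\\
\kappa &:= \lambda_1-\lambda_d \, , &
\zeta &:= \sigma_1+\dots+\sigma_{d-1}-\frac{d-1}{2}\,\sigma_d \, .
\end{align*}
Under composition, $\sigma_d$ is additive, while $\sigma_j$, $\kappa$, and $\zeta$ are subadditive. Moreover $\zeta=\sum_{j=1}^{d-1}j(d-j)\gamma_j$; see \cite[Prop.~2.5, Lemma~2.6]{B}. Hence, for $d\ge2$, there is $b_d>0$ such that
\begin{equation}\label{e.compare}
\kappa(L)\le 2\zeta(L) \qquad\text{and}\qquad \max_j\gamma_j(L)\ge b_d\,\zeta(L) \, .
\end{equation}
For $d=1$ both $\kappa$ and $\zeta$ vanish.

Given $A\in\Aut(\E,T)$ with finest dominated splitting $\E_1\oplus\dots\oplus\E_k$, define
$$
K(A,\nu):=\lim_{n\to\infty}\frac1n\int\kappa(A^n(x))\,d\nu(x) \, ,\qquad
\Kf(A):=\max_i\sup_{\nu\in\cM(T)}K(A|\E_i,\nu) \, .
$$
The function $\Kf$ is upper semicontinuous, and its zero set is $\cR$; see \cite[\S\S 2.2--2.3]{B}. These facts require no hypothesis on $T$ or on the dimension of $X$.

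\subsection{Perturbations that preserve a splitting}

The restriction of $A$ to a bundle of its finest dominated splitting has no nontrivial dominated splitting. Also, dominated splittings persist under perturbation and vary continuously; see \cite[Appendix~B]{BDV}. We will use persistence in the following form.

\begin{lemma}\label{l.conjugacy}
Let $\E_1\oplus\dots\oplus\E_k$ be a dominated splitting for $B_0$. It is also dominated for every automorphism near $B_0$ that preserves each $\E_i$. Moreover, every $B$ near $B_0$ is conjugate to an automorphism $B'$ that preserves each $\E_i$, in such a way that $B'\to B_0$ as $B\to B_0$.
\end{lemma}

\begin{proof}
The first assertion is clear from the definition. For the second, let $\Pi_i$ be the projections associated with the given splitting, and let $\tilde\Pi_i$ be those associated with its continuation $\tilde\E_1\oplus\dots\oplus\tilde\E_k$ for $B$. The map $\Theta:=\sum_i\tilde\Pi_i\Pi_i$ is close to the identity and sends $\E_i$ onto $\tilde\E_i$. Take $B'(x):=\Theta(Tx)^{-1}B(x)\Theta(x)$.
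\end{proof}

Conjugation changes neither the Lyapunov exponents nor the indices of domination.

\subsection{Setting up the proof}

We say that a compact set $\cN\subset\cM(T)$ \emph{admits small boundaries} if the open sets whose boundaries are null for all $\nu\in\cN$ form a basis of the topology. For $\cN=\cM(T)$ this is the small boundary property. A singleton $\{\mu\}$ always admits small boundaries, since all but countably many level sets of a continuous function are $\mu$-null.

\begin{proposition}\label{p.conformal}
Let $T$ be minimal and $X$ infinite, and suppose that $\cN\subset\cM(T)$ admits small boundaries. If $A\in\Aut(\E,T)$ has no nontrivial dominated splitting, then for every $\epsilon>0$ there is $\tilde A\in\Aut(\E,T)$ such that $\|\tilde A-A\|<\epsilon$ and $K(\tilde A,\nu)<\epsilon$ for all $\nu\in\cN$.
\end{proposition}

\begin{proof}[Proof of part~(a) of the Main Theorem, assuming the proposition]
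If $X$ is finite then it is a periodic orbit. In this case the generalized eigenspaces of the return map, grouped by modulus, show that every automorphism belongs to $\cR$.

Suppose that $X$ is infinite, and let $A\in\Aut(\E,T)$ and $\epsilon>0$. Apply the proposition, with $\cN=\cM(T)$, to the restriction of $A$ to each bundle $\E_i$ of its finest dominated splitting. We obtain $\tilde A$ arbitrarily close to $A$, preserving each $\E_i$, such that $K(\tilde A|\E_i,\nu)<\epsilon/2$ for all $i$ and $\nu$. The finest dominated splitting of $\tilde A$ refines $\E_1\oplus\dots\oplus\E_k$, so $\Kf(\tilde A)<\epsilon$. Thus each of the open sets $\{\Kf<\epsilon\}$ is dense, and $\cR$ is residual.
\end{proof}

\begin{proof}[Proof of the corollaries, assuming the Main Theorem]
The path $A\,(A^*A)^{-t/2}$, $t\in[0,1]$, joins any automorphism $A$ to an isometric one, and all indices of an isometric automorphism are free. Since the components of $\Aut(\E,T)$ are open, Corollary~\ref{c.domination} follows from part~(b).

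If $d\ge2$ and the small boundary property fails, the same argument gives a nonempty open set of flexible $B$ with $J(B)\neq\emptyset$. This set is disjoint from $\cR$. Together with part~(a) and \eqref{e.mdim}, this proves Corollary~\ref{c.iff}.

Finally, $A\mapsto(\det A)^{-1/2}A$ is a continuous open retraction from the $2\times2$ cocycles of positive determinant onto $C(X,\SL(2,\R))$, and it preserves $J(A)$ and $\Gamma(A)$. For $\SL(2,\R)$-cocycles, $J(A)=\emptyset$ means uniform hyperbolicity. Uniform subexponential growth is equivalent to the vanishing of the exponents of all invariant measures \cite[Prop.~1]{AB}. Corollary~\ref{c.SL2} follows.
\end{proof}

\section{Removing non-conformality}\label{s.conformal}

In this section $T$ is minimal, $X$ is infinite, and $A$ has no nontrivial dominated splitting. Fix $\epsilon$ with $0<\epsilon<\frac12\min_x\m(A(x))$. A \emph{chain} of length $n$ at $x$ is a sequence of linear maps
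$$
L_t\colon\E(T^tx)\to\E(T^{t+1}x) \, ,\qquad \|L_t-A(T^tx)\|<\epsilon \qquad (0\le t<n) \, .
$$
Its \emph{product} is $L_{n-1}\cdots L_0$. The maps that occur in chains, and their inverses, are uniformly bounded. Proposition~\ref{p.conformal} rests on the following strengthening of \cite[Main Lemma~3.1]{B}.

\begin{lemma}\label{l.segment}
There is $N$ such that for every $x\in X$ and $n\ge N$, some chain of length $n$ at $x$ has a product $M$ with $\zeta(M)<\epsilon n$.
\end{lemma}

\subsection{Preliminary lemmas}

We quote two results of Bochi. Neither involves the dimension of $X$. The first relies on the characterization of domination in \cite{BG}.

\begin{lemma}[{\cite[Lemma~3.3]{B}}]\label{l.move}
For each $i\in\{1,\dots,d-1\}$ there are $m_i\ge1$ and a nonempty open set $W_i\subset X$ with the following property. Whenever $x\in W_i$, and $E\subset\E(x)$ and $F\subset\E(T^{m_i}x)$ are subspaces of dimensions $i$ and $d-i$, there is a chain of length $m_i$ at $x$ whose product $R$ satisfies $R(E)\cap F\neq\{0\}$.
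\end{lemma}

\begin{lemma}[{\cite[Lemma~3.7]{B}}]\label{l.drop}
Given invertible $d\times d$ matrices $P$, $Q$ and $i\in\{1,\dots,d-1\}$, there are subspaces $E$, $F$ of dimensions $i$, $d-i$ such that every invertible $R$ with $R(E)\cap F\neq\{0\}$ satisfies
$$
\sigma_i(QRP)\le\sigma_i(P)+\sigma_i(Q)-2\min\{\gamma_i(P),\gamma_i(Q)\}+c_d\max\{1,\log\|R\|\} \, .
$$
The constant $c_d$ depends only on $d$.
\end{lemma}

\subsection{Proof of Lemma~\ref{l.segment}}

The idea is to run the argument of \cite[\S 3.2]{B} on a chain that is already almost optimal. If the optimal growth rate of $\zeta$ were positive, one more modification of that chain would improve on it.

\begin{proof}
Let $f_n(x)$ be the infimum of $\zeta$ over the products of chains of length $n$ at $x$. Since chains can be concatenated, the sequence $\sup f_n$ is subadditive. We must show that
$$
z:=\lim_n \frac{\sup f_n}{n}=\inf_n \frac{\sup f_n}{n}
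$$
vanishes. Suppose that $z>0$; in particular $d\ge2$. Fix $\delta\in(0,b_dz/4)$, and fix $p$ with $\sup f_p<(z+\delta)p$. Below, $O(1)$ stands for quantities that are bounded independently of $n$.

Given a large $n$, choose $x$ with $f_n(x)>zn-1$. Build a chain $L_0,\dots,L_{n-1}$ at $x$ by concatenating chains of length $p$ whose products have $\zeta<(z+\delta)p$, followed by fewer than $p$ unperturbed maps. Write $L_{[s,t)}:=L_{t-1}\cdots L_s$ and $M:=L_{[0,n)}$. Then
\begin{equation}\label{e.subchains}
\zeta(M)>zn-1 \, ,\qquad \zeta(L_{[s,t)})\le(z+\delta)(t-s)+O(1) \quad (0\le s\le t\le n) \, .
\end{equation}

By \eqref{e.compare}, there is $i$ with $\gamma_i(M)\ge b_dzn-O(1)$. As $t$ runs from $0$ to $n$, the number $\gamma_i(L_{[0,t)})$ goes from $0$ to $\gamma_i(M)$ in steps of size $O(1)$. By minimality, orbits visit $W_i$ with bounded gaps. So there is $t\in[0,n-m_i]$ such that $T^tx\in W_i$ and
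$$
\gamma_i(P)=\tfrac12\gamma_i(M)+O(1) \, ,\qquad\text{where } P:=L_{[0,t)} \, .
$$

Put $Q:=L_{[t+m_i,n)}$ and $\Delta_j:=\sigma_j(P)+\sigma_j(Q)-\sigma_j(M)$. Then $\Delta_0=0$, $\Delta_d=O(1)$, and $\Delta_j\ge-O(1)$ for all $j$. By \eqref{e.subchains},
$$
\Delta_1+\dots+\Delta_{d-1}=\zeta(P)+\zeta(Q)-\zeta(M)+O(1)\le\delta n+O(1) \, .
$$
Hence $\Delta_j\le\delta n+O(1)$ for every $j$, and
$$
\gamma_i(P)+\gamma_i(Q)-\gamma_i(M)=\Delta_i-\tfrac12(\Delta_{i-1}+\Delta_{i+1})\ge-\delta n-O(1) \, .
$$
It follows that $2\min\{\gamma_i(P),\gamma_i(Q)\}\ge(b_dz-2\delta)n-O(1)$.

Take the subspaces $E$, $F$ given by Lemma~\ref{l.drop}, and replace $L_t,\dots,L_{t+m_i-1}$ with the chain given by Lemma~\ref{l.move}. Call its product $R$. The result is again a chain at $x$, and its product is $QRP$. We have $\sigma_j(QRP)\le\sigma_j(P)+\sigma_j(Q)+O(1)$ for all $j$, with equality up to $O(1)$ for $j=d$. For $j=i$ we use the better bound of Lemma~\ref{l.drop}. Therefore
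\begin{align*}
zn-1<\zeta(QRP) &\le \zeta(P)+\zeta(Q)-(b_dz-2\delta)n+O(1)\\
&\le (z-b_dz+3\delta)n+O(1) \, .
\end{align*}
Since $3\delta<b_dz$, this is false for large $n$.
\end{proof}

\subsection{Patching the chains}

This step follows \cite{AB} and \cite[\S 4]{B}.

\begin{proof}[Proof of Proposition~\ref{p.conformal}]
It suffices to find, for each small $\epsilon$, an automorphism with $\|\tilde A-A\|\le\epsilon$ and $K(\tilde A,\nu)\le4\epsilon$ for all $\nu\in\cN$. Let $N$ be given by Lemma~\ref{l.segment}, and let $C>0$ bound $\zeta$ on the maps that occur in chains. Call a Borel set \emph{tame} if its boundary is null for every $\nu\in\cN$. The tame sets form a $T$-invariant algebra.

Since $T$ has no periodic points, there is a nonempty tame open set $U$ whose first return time $r$ is at least $N$. By minimality, $r$ is bounded by some $N'$. The level sets of $r$ in $U$ are tame.

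By local triviality, a chain given by Lemma~\ref{l.segment} at one point extends to a continuous family of chains at the nearby points, satisfying the same strict inequality. By compactness, we can therefore partition $U$ into finitely many tame sets $U_\alpha$ with two properties. First, $r$ has a constant value $n_\alpha$ on $U_\alpha$. Second, there are chains $L_{\alpha,0}(x),\dots,L_{\alpha,n_\alpha-1}(x)$ at the points $x\in U_\alpha$, depending continuously on $x$, whose products have $\zeta<\epsilon n_\alpha$. The sets $T^tU_\alpha$, $0\le t<n_\alpha$, form a partition of $X$.

By Lemma~\ref{l.nbhd}, there is an open set $W\supset\bigcup_\alpha\partial U_\alpha$ such that $\nu(W)<\epsilon/(CN')$ for all $\nu\in\cN$. Each set $U_\alpha\setminus W$ is compact and lies in the interior of $U_\alpha$. Take a continuous function $\beta_\alpha\colon X\to[0,1]$, supported in that interior and equal to $1$ on $U_\alpha\setminus W$. Define
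$$
\tilde A(T^tx):=(1-\beta_\alpha(x))\,A(T^tx)+\beta_\alpha(x)\,L_{\alpha,t}(x) \qquad (x\in U_\alpha,\ 0\le t<n_\alpha) \, .
$$
Then $\tilde A$ is continuous, and $\|\tilde A(x)-A(x)\|<\epsilon$ for all $x$.

For $x\in U$ we have $\zeta(\tilde A^{r(x)}(x))\le\epsilon r(x)+CN'\one_W(x)$. Cutting an arbitrary orbit segment at its visits to $U$, we get
$$
\zeta(\tilde A^n(x))\le\epsilon n+CN'\Big(2+\sum_{t=0}^{n-1}\one_W(T^tx)\Big) \, .
$$
Integrating with respect to $\nu\in\cN$ and using $\kappa\le2\zeta$, we obtain $K(\tilde A,\nu)\le4\epsilon$.
\end{proof}

\section{Obtaining control from large boundaries}\label{s.control}

By an \emph{extension} of $T$ we mean a locally trivial bundle $\pi\colon Y\to X$ with nonempty compact Hausdorff fiber, together with a homeomorphism $S$ of $Y$ such that $\pi\circ S=T\circ\pi$. Sections of bundles are always continuous. The goal of this section is the following result.

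\begin{mainlemma}\label{l.main}
Suppose that $T$ is minimal and does not have the small boundary property. Let $\V$ be a vector bundle over $X$ of positive dimension, with a continuous norm $|\cdot|$. Then there exist $c>0$ and $\mu\in\cM(T)$ with the following property.

For every continuous $\phi\colon X\to[0,\infty)$ with $\int\phi\,d\mu<c$ and every $\eta>0$, there is a section $u$ of $\V$, with $|u|\le1$, such that the following holds. Given any extension $(Y,S)$ of $T$ and any continuous map $y\in Y\mapsto w(y)\in\V(\pi y)$ with $|w|\le1$, there are $m\in\cM(S)$ and a closed set $H\subset Y$ satisfying:
\begin{enumerate}
\item[(i)] $u\circ\pi=w$ on $H$;
\item[(ii)] $m(H)\ge c+\int\phi\circ\pi\,dm$;
\item[(iii)] $m\big(\{u\circ\pi\neq0\}\setminus H\big)<\eta$.
\end{enumerate}
\end{mainlemma}

The map $w$ is the feedback rule mentioned in the introduction. The function $\phi$ will measure the distortion left over by Proposition~\ref{p.conformal}, and (ii) says that the control acts often enough to outweigh it.

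For the rest of this section we assume the hypotheses of the Main Lemma. In particular $X$ is infinite, so $T$ has no periodic points.

\subsection{Persistent zeros}

Let $Z(g)$ denote the zero set of a section or function $g$. For $\cN\subset\cM(T)$ compact and $c>0$, let
$$
\cO(\cN,c):=\{\, g \text{ section of } \V \; ; \; \nu(Z(g))<c \text{ for all }\nu\in\cN \,\} \, .
$$
This set is invariant under multiplication by nonzero constants. It is open in the uniform topology, by Lemma~\ref{l.nbhd} and the fact that $|g|$ is bounded away from zero outside any open neighborhood of $Z(g)$.

\begin{lemma}\label{l.zeros}
There exist $c>0$ and $\mu\in\cM(T)$ such that, for every compact neighborhood $\cN$ of $\mu$, the set $\cO(\cN,2c)$ is not dense in the space of sections.
\end{lemma}

\begin{proof}
Suppose not, and fix $c>0$. Then $\cM(T)$ is covered by finitely many compact sets $\cN$ for which $\cO(\cN,2c)$ is open and dense. Hence $\cO(\cM(T),2c)$ is open and dense. Since $c$ is arbitrary, Baire's theorem shows that the sections whose zero sets have zero probability are dense. We will deduce the small boundary property, which is a contradiction.

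Let $q:=\dim\V$, and let $\Lambda$ be a compact subset of a trivializing domain of $\V$. Every element of $C(\Lambda,\R^q)$ extends to a section of $\V$. So the set
$$
\cG_\Lambda:=\{\, f\in C(\Lambda,\R^q) \; ; \; Z(f) \text{ has zero probability} \,\}
$$
is dense. By the openness argument above, it is also a $G_\delta$ set.

Fix integers $p_1<\dots<p_q$. As there are no periodic points, $X$ is covered by finitely many sets $\Lambda$ as above for which $T^{p_1}\Lambda,\dots,T^{p_q}\Lambda$ are pairwise disjoint. For each of them, the bounded linear map
$$
C(X,\R)\to C(\Lambda,\R^q) \, ,\qquad h\mapsto(h\circ T^{p_1},\dots,h\circ T^{p_q})|\Lambda
$$
is onto by Tietze's theorem, and hence open. Thus the preimage of $\cG_\Lambda$ is residual. There are countably many choices of $p_1,\dots,p_q$. So, for a residual set of $h\in C(X,\R)$, all the sets
$$
T^{-p_1}Z(h)\cap\dots\cap T^{-p_q}Z(h)
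$$
have zero probability. By Poincar\'e recurrence, these sets cover $Z(h)$ up to a set of zero probability. Therefore $Z(h)$ itself has zero probability.

Now let $U$ be an open neighborhood of a point $x$. We can choose $h$ in this residual set so that $h(x)>0$ and $h<0$ outside $U$. Then $\{h>0\}$ is an open neighborhood of $x$ contained in $U$, and its boundary lies in $Z(h)$. This proves the small boundary property.
\end{proof}

\subsection{Almost invariant sections}

An extension need not have a section, still less an invariant one. The next lemma provides a substitute.

\begin{lemma}\label{l.sections}
Let $(Y,S)$ be an extension of $T$ and let $\theta>0$. There exist an open set $\Omega\subset X$, a section $s\colon\Omega\to Y$, and a compact set $\Lambda\subset\Omega\cap T^{-1}\Omega$ such that $S\circ s=s\circ T$ on $\Lambda$, and $\nu(\Lambda)>1-\theta$ for all $\nu\in\cM(T)$.
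\end{lemma}

\begin{proof}
Fix an integer $N>2/\theta$. Take a nonempty open set $U$ that carries a section $s_0\colon U\to Y$ and satisfies $U\cap T^jU=\emptyset$ for $0<j<N$. Take a continuous $h\colon X\to[0,1]$ that vanishes outside $U$ and equals $1$ on some nonempty open set. By minimality, there is an integer $M$ such that every $x$ satisfies $h(T^tx)=1$ for some $t$ with $|t|\le M$. Put
$$
q_t(x):=(M^2+1)\,h(T^tx)-t^2 \qquad (t\in\Z) \, .
$$
Then $\max_tq_t(x)\ge1$, so every maximizer $t$ satisfies $|t|\le M$ and $T^tx\in U$. Let $\tau^-(x)$ and $\tau^+(x)$ be the least and the greatest maximizers. They are bounded Borel functions. The set $\Omega:=\{\tau^-=\tau^+\}$ is open, and on it the common value $\tau$ is locally constant. Define
$$
s(x):=S^{-\tau(x)}\big(s_0(T^{\tau(x)}x)\big) \qquad (x\in\Omega) \, .
$$
Then $S\circ s=s\circ T$ on the open set
$$
\Omega':=\{\,x\in\Omega\cap T^{-1}\Omega \; ; \; \tau(Tx)=\tau(x)-1\,\} \, .
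$$

Notice that $q_{t-1}(Tx)=q_t(x)+2t-1$. If $t$ is a maximizer for $x$ and $t'-1$ is a maximizer for $Tx$, then $q_t(x)\ge q_{t'}(x)$ and $q_{t'}(x)+2t'\ge q_t(x)+2t$, whence $t\le t'$. Consequently
\begin{equation}\label{e.monotone}
\tau^-(x)\le\tau^+(x)\le1+\tau^-(Tx)\le1+\tau^+(Tx) \, .
\end{equation}
Let $\Delta(x):=1+\tau^+(Tx)-\tau^-(x)\ge0$. If $\Delta(x)=0$ then $x\in\Omega'$. Otherwise $\Delta(x)\ge N$, because $\Delta(x)$ is the difference between two times at which the orbit of $x$ visits $U$. For $\nu\in\cM(T)$, the middle inequality in \eqref{e.monotone} gives
$$
\int\Delta\,d\nu=1+\int(\tau^+-\tau^-)\,d\nu\le2 \, .
$$
So $\nu(X\setminus\Omega')\le2/N<\theta$. Apply Lemma~\ref{l.nbhd} to the closed set $X\setminus\Omega'$, and let $\Lambda$ be the complement of the resulting open set.
\end{proof}

\subsection{Proof of Main Lemma~\ref{l.main}}

Lemma~\ref{l.zeros} gives a class of sections whose zeros are unavoidably frequent. Within this class we choose a section $g$ whose zeros are almost as rare as possible, and we obtain $u$ by magnifying $g$ near its zero set. Every small modification of $g$ must then vanish at almost all the times that are available to it.

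\begin{proof}
Take $c$ and $\mu$ from Lemma~\ref{l.zeros}, and let $\phi$ and $\eta$ be given. For a closed set $Z$, put
$$
\capa(Z):=\max_{\nu\in\cM(T)}\Big(\nu(Z)-\int\phi\,d\nu\Big) \, .
$$
The set $\cN:=\{\nu \; ; \; \int\phi\,d\nu\le c\}$ is a compact neighborhood of $\mu$. So some ball of sections misses $\cO(\cN,2c)$. After rescaling, we find a section $f$ such that
\begin{equation}\label{e.ball}
\sup|g-f|\le2 \quad\Longrightarrow\quad \capa(Z(g))\ge c \, .
\end{equation}

Let $\cG$ be the set of sections that agree with $f$ on $\{|f|\ge1\}$. If $g\in\cG$, then the section
$$
\frac{g}{\max\big\{1,\ |g|/\max\{1,|f|\}\big\}}
$$
has the same zeros as $g$, equals $f$ on $\{|f|\ge1\}$, and has norm at most $1$ elsewhere. Thus \eqref{e.ball} applies to it, and
$$
b:=\inf_{g\in\cG}\capa(Z(g))\ge c \, .
$$

Fix $g\in\cG$ with $\capa(Z(g))<b+\eta$. By Lemma~\ref{l.nbhd}, there is $r\in(0,1/2)$ such that
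\begin{equation}\label{e.upper}
\capa(D)<b+\eta \, ,\qquad\text{where } D:=\{|g|\le2r\} \, .
\end{equation}
Define
$$
\beta:=\min\big\{1,\max\{0,\,2-|g|/r\}\big\} \, ,\qquad u:=\beta g/r \, .
$$
Then $|u|\le1$, and both $\beta$ and $u$ vanish outside $D$.

Let $v$ be any section of $\V$ with $|v|\le1$. Since $D$ does not meet $\{|f|\ge1\}$, the section $g-r\beta v$ belongs to $\cG$. At a zero of this section we have $|g|\le r$, so $\beta=1$ and $u=v$. Hence
\begin{equation}\label{e.lower}
\capa\big(D\cap\{u=v\}\big)\ge b \, .
\end{equation}

Now let $(Y,S)$ and $w$ be given, and put $H:=\pi^{-1}(D)\cap\{u\circ\pi=w\}$. This set is closed and satisfies (i). For $\theta>0$, take $\Omega$, $s$, $\Lambda$ from Lemma~\ref{l.sections}. Multiplying $w\circ s$ by a cutoff function supported in $\Omega$, we get a section $v$ of $\V$ with $|v|\le1$ and $v=w\circ s$ on $\Lambda$. Let $\nu_\theta\in\cM(T)$ attain the maximum defining the left side of \eqref{e.lower}, and put $m_\theta:=s_*(\nu_\theta|\Lambda)$. This measure has mass between $1-\theta$ and $1$. Since $\phi\ge0$,
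$$
m_\theta(H)-\int\phi\circ\pi\,dm_\theta\ge b-\theta \, .
$$
Moreover $S_*m_\theta=s_*(\nu_\theta|T\Lambda)$, which differs from $m_\theta$ by at most $2\theta$ in total variation.

Let $m$ be a weak-star cluster point of $m_\theta$ as $\theta\to0$. Then $m\in\cM(S)$. As $H$ is closed,
$$
m(H)-\int\phi\circ\pi\,dm\ge b\ge c \, ,
$$
which is (ii). On the other hand, applying \eqref{e.upper} to $\pi_*m$ gives
$$
m(\pi^{-1}D)-\int\phi\circ\pi\,dm<b+\eta \, .
$$
Subtracting, we get $m(\pi^{-1}D\setminus H)<\eta$, and (iii) follows.
\end{proof}

\section{Prescribing the gaps}\label{s.gaps}

In this section we prove part~(b) of the Main Theorem. We write $|\cdot|$ and $\langle\cdot,\cdot\rangle$ for the euclidean norm and inner product on $\R^J$, where $J$ is a nonempty finite set.

\subsection{A criterion for exact averages}

The following lemma converts approximate control of Birkhoff averages into exact values for ergodic measures.

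\begin{lemma}\label{l.exact}
Let $S$ be a homeomorphism of a compact Hausdorff space $Y$, let $G\colon Y\to\R^J$ be continuous, and let $\rho,\alpha>0$. Suppose that for every continuous $a\colon Y\to\R^J$ with $|a|\le1$ and $|a\circ S-a|\le\alpha$, there is $m\in\cM(S)$ such that
\begin{equation}\label{e.criterion}
\int\langle a,G\rangle\,dm\ge\rho-m\{|a|<1\} \, .
\end{equation}
Then every $\xi\in\R^J$ with $|\xi|<\rho$ equals $\int G\,dm$ for some ergodic $m\in\cM(S)$.
\end{lemma}

\begin{proof}
Put $F:=G-\xi$ and $C:=\sup|F|$. Fix $R>0$ so large that
$$
2C/R\le\alpha \qquad\text{and}\qquad \rho':=\rho-|\xi|-2C^2/R>0 \, .
$$
Let $\Phi(z):=|z|^2/(2R)$ if $|z|\le R$, and $\Phi(z):=|z|-R/2$ otherwise. The gradient $\nabla\Phi(z)=z/\max\{R,|z|\}$ is $(1/R)$-Lipschitz.

For $\omega\in(0,1/2)$, consider the continuous function
$$
z_\omega:=\sum_{p=1}^\infty(1-\omega)^{p-1}\,F\circ S^{-p} \, .
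$$
It satisfies $\omega|z_\omega|\le C$ and
\begin{equation}\label{e.leak}
z_\omega\circ S=(1-\omega)z_\omega+F \, .
\end{equation}
In particular $|z_\omega\circ S-z_\omega|\le2C$. So the hypothesis applies to $a:=-\nabla\Phi\circ z_\omega$, and yields a measure $m_\omega$. By invariance, Taylor's inequality, and the fact that $\langle a,z_\omega\rangle\le0$,
\begin{align*}
0=\int\big(\Phi\circ z_\omega\circ S-\Phi\circ z_\omega\big)\,dm_\omega
&\le\int\langle-a,F-\omega z_\omega\rangle\,dm_\omega+\frac{2C^2}{R}\\
&\le-\int\langle a,G\rangle\,dm_\omega+|\xi|+\frac{2C^2}{R} \, .
\end{align*}
Since $|a|<1$ exactly where $|z_\omega|<R$, comparison with \eqref{e.criterion} gives
\begin{equation}\label{e.tight}
m_\omega\{|z_\omega|<R\}\ge\rho' \, .
\end{equation}

Let $\hat Y$ be the one-point compactification of $Y\times\R^J$. The map
$$
\hat S(y,z):=(Sy,z+F(y))
$$
extends to a homeomorphism of $\hat Y$ that fixes $\infty$. Let $\hat m_\omega$ be the image of $m_\omega$ under $y\mapsto(y,z_\omega(y))$. If $f$ is continuous and compactly supported in $Y\times\R^J$, then \eqref{e.leak} gives
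$$
\Big|\int(f\circ\hat S-f)\,d\hat m_\omega\Big|\le\sup_{y,z}\big|f(Sy,z+F(y))-f(Sy,(1-\omega)z+F(y))\big| \, ,
$$
and the right side tends to $0$ with $\omega$. So any cluster point of $\hat m_\omega$ as $\omega\to0$ belongs to $\cM(\hat S)$. By \eqref{e.tight}, it gives mass at least $\rho'$ to the compact set $\hat\Lambda:=Y\times\{|z|\le R\}$.

By Bauer's maximum principle, the affine upper semicontinuous function $\hat m\mapsto\hat m(\hat\Lambda)$ attains its maximum over $\cM(\hat S)$ at an ergodic measure $\hat m$. Then $\hat m(\hat\Lambda)>0$, so $\hat m\{\infty\}=0$, and $\hat m$ projects to an ergodic measure $m\in\cM(S)$. Almost every $(y,z)\in\hat\Lambda$ returns to $\hat\Lambda$ infinitely often, so the Birkhoff sums of $F$ at $y$ have a bounded subsequence. By the ergodic theorem, $\int F\,dm=0$.
\end{proof}

\subsection{Flags}\label{ss.flags}

From now on, fix $A\in\Aut(\E,T)$ with finest dominated splitting $\E_1\oplus\dots\oplus\E_k$, and write $J:=J(A)$. If $J=\emptyset$, part~(b) follows from the persistence of domination, so we assume that $J\neq\emptyset$. We change the Riemannian metric so that the $\E_i$ are mutually orthogonal. This affects neither the topology of $\Aut(\E,T)$ nor the exponents.

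A linear map between two fibers is \emph{block diagonal} if it respects each $\E_i$. For an invertible map $L$ of this kind, put $\kappa_*(L):=\sum_i\kappa(L|\E_i)$. Let $\Aut_0$ be the set of block diagonal automorphisms.

Let $\pi\colon Y\to X$ be the bundle whose fiber over $x$ consists of the complete flags $y=(F_0\subset F_1\subset\dots\subset F_d)$ in $\E(x)$ that pass through all the subspaces $\E_1(x)\oplus\dots\oplus\E_i(x)$. Each line $\ell_j(y):=F_j\cap F_{j-1}^\perp$ lies in one of the spaces $\E_i(x)$. The lines $\ell_j(y)$ and $\ell_{j+1}(y)$ lie in the same one exactly when $j\in J$.

Given a block diagonal isomorphism $L$ defined on $\E(x)$, and a unit vector $v\in\ell_j(y)$, define
$$
\psi_j(L,y):=\log\operatorname{dist}(Lv,LF_{j-1}) \, ,\qquad
\Psi(L,y):=\big(\psi_j(L,y)-\psi_{j+1}(L,y)\big)_{j\in J} \, .
$$
Thus $\psi_j$ is the logarithm of the expansion of $L$ on $F_j/F_{j-1}$. If $\ell_j(y)\subset\E_i(x)$, then $\psi_j(L,y)$ lies between $\log\m(L|\E_i)$ and $\log\|L|\E_i\|$. Therefore
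\begin{equation}\label{e.Psi}
\Psi(L'L,y)=\Psi(L',Ly)+\Psi(L,y) \, ,\qquad |\Psi(L,y)|\le d\,\kappa_*(L) \, .
\end{equation}

Each $B\in\Aut_0$ acts on flags. This defines an extension $(Y,S_B)$ of $T$ and a continuous function $G_B(y):=\Psi(B(\pi y),y)$.

\begin{lemma}\label{l.exponents}
Suppose that $\E_1\oplus\dots\oplus\E_k$ is dominated for $B\in\Aut_0$. Let $m\in\cM(S_B)$ be ergodic, and suppose that $\xi:=\int G_B\,dm$ has nonnegative entries. Then $\chi_j(B,\pi_*m)-\chi_{j+1}(B,\pi_*m)=\xi_j$ for all $j\in J$.
\end{lemma}

\begin{proof}
Put $\bar\psi_j:=\int\psi_j(B(\pi y),y)\,dm(y)$. The spaces $F_j$ form invariant subbundles for the pullback of $B$ to $Y$. By the determinant formula, the Lyapunov exponents of $m$ on $F_j$ add up to $\bar\psi_1+\dots+\bar\psi_j$. Counted with multiplicity, they include the exponents on $F_{j-1}$, so the additional exponent is $\bar\psi_j$. It follows that the exponents of $B|\E_i$ with respect to $\pi_*m$ are the numbers $\bar\psi_j$ for which $\ell_j\subset\E_i$.

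The sequence $\bar\psi_j$ is nonincreasing inside each block because $\xi_j\ge0$, and it decreases from one block to the next by domination. Hence $\bar\psi_j=\chi_j(B,\pi_*m)$ for all $j$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of part~(b) of the Main Theorem]
Let $\cV$ be an open neighborhood of $A$ in $\Aut_0$ on which the splitting is dominated, and on which $|G_B|$ is bounded by a constant $C$. Let $c$ and $\mu$ be given by the Main Lemma for the bundle
$$
\V:=\End(\E_1)\oplus\dots\oplus\End(\E_k) \, ,
$$
with the operator norm. Fix $\delta\in(0,1)$ so small that $A_1\exp(\delta u)\in\cV$ whenever $A_1\in\Aut_0$ satisfies $\|A_1-A\|<\delta$ and $u$ is a section of $\V$ with $|u|\le1$. Put $\delta':=\delta/d$.

Apply Proposition~\ref{p.conformal}, with $\cN=\{\mu\}$, to each restriction $A|\E_i$. We obtain $A_1\in\Aut_0$ with $\|A_1-A\|<\delta$ and $\sum_iK(A_1|\E_i,\mu)<\delta'c/d$. So we can fix $n$ such that the function
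$$
\phi(x):=\frac{d}{\delta'n}\,\kappa_*(A_1^n(x))
$$
satisfies $\int\phi\,d\mu<c$. Set
\begin{equation}\label{e.constants}
\rho:=\frac{\delta'c}{2} \, ,\qquad \alpha:=\eta:=\frac{\rho}{4n(C+1)} \, .
\end{equation}
Let $u$ be the section given by the Main Lemma for $\phi$ and $\eta$, and define
$$
B_0(x):=A_1(x)\exp(\delta u(x)) \, .
$$
Then $B_0\in\cV$.

By uniform continuity, there is $\epsilon>0$ with the following property. For every $x$, any block diagonal maps $L_t\colon\E(T^tx)\to\E(T^{t+1}x)$ with $\|L_t-A_1(T^tx)\|\le3\epsilon$, $0\le t<n$, are invertible and satisfy
\begin{equation}\label{e.n-step}
\frac dn\,\kappa_*(L_{n-1}\cdots L_0)\le\delta'\phi(x)+\frac\rho2 \, .
\end{equation}

\begin{claim}\label{cl.criterion}
If $B\in\cV$ and $\|B-B_0\|<\epsilon$, then $S:=S_B$ and $G:=G_B$ satisfy the hypothesis of Lemma~\ref{l.exact}, with the constants in \eqref{e.constants}.
\end{claim}

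\begin{proof}[Proof of the claim]
Let $a\colon Y\to\R^J$ be continuous, with $|a|\le1$ and $|a\circ S-a|\le\alpha$. Let $w(y)$ be the endomorphism of $\E(\pi y)$ that acts on each line $\ell_j(y)$ as multiplication by
$$
\frac1d\sum_{i\in J,\ i\ge j}a_i(y) \, .
$$
Then $w$ is continuous, $w(y)\in\V(\pi y)$, and $|w|\le1$. The map $\exp(\delta w(y))$ fixes the flag $y$, and
$$
\Psi\big(\exp(\delta w(y)),y\big)=\delta'a(y) \, .
$$
Let $m$ and $H$ be given by the Main Lemma for $(Y,S)$ and $w$. Define
$$
L(y):=B(\pi y)\exp\big(-\delta\one_H(y)w(y)\big) \, ,\qquad
e(y):=G(y)-\delta'\one_H(y)a(y) \, .
$$
The map $L(y)$ sends the flag $y$ to $Sy$. By \eqref{e.Psi}, $e(y)=\Psi(L(y),y)$. Also $|e|\le C+1$.

Call $y$ \emph{bad} if $y\notin H$ and $u(\pi y)\neq0$. By (iii), the bad points have measure less than $\eta$. If $y$ is not bad, then $u(\pi y)=\one_H(y)w(y)$ by (i), and so
$$
\|L(y)-A_1(\pi y)\|\le\|B-B_0\|\exp\delta\le3\epsilon \, .
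$$
If none of $y,Sy,\dots,S^{n-1}y$ is bad, then \eqref{e.Psi} and \eqref{e.n-step} give
$$
\Big|\frac1n\sum_{t=0}^{n-1}e(S^ty)\Big|=\frac1n\Big|\Psi\big(L(S^{n-1}y)\cdots L(y),\,y\big)\Big|\le\delta'\phi(\pi y)+\frac\rho2 \, .
$$
The remaining points $y$ have measure at most $n\eta$, and for them the left side is at most $C+1$. Using the invariance of $m$ and the bound $|a\circ S^t-a|\le n\alpha$ for $t<n$, we get
\begin{align*}
\int\langle a,e\rangle\,dm
&=\frac1n\sum_{t=0}^{n-1}\int\langle a\circ S^t,e\circ S^t\rangle\,dm\\
&\ge-\int\Big|\frac1n\sum_{t=0}^{n-1}e\circ S^t\Big|\,dm-n\alpha(C+1)\\
&\ge-\delta'\int\phi\circ\pi\,dm-\frac\rho2-n(\eta+\alpha)(C+1)\\
&=-\delta'\int\phi\circ\pi\,dm-\rho \, .
\end{align*}
Together with (ii), this yields
\begin{align*}
\int\langle a,G\rangle\,dm
&=\delta'\int_H|a|^2\,dm+\int\langle a,e\rangle\,dm\\
&\ge\delta'\Big(m(H)-\int\phi\circ\pi\,dm\Big)-\rho-\delta'm\{|a|<1\}\\
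&\ge\rho-m\{|a|<1\} \, .\qedhere
\end{align*}
\end{proof}

Let $B$ be as in the claim. By Lemmas~\ref{l.exact} and~\ref{l.exponents}, for every $\xi\in[0,\infty)^J$ with $|\xi|<\rho$ there is an ergodic $\nu\in\cM(T)$ such that
$$
\chi_j(B,\nu)-\chi_{j+1}(B,\nu)=\xi_j \qquad\text{for all } j\in J \, .
$$
The case $\xi=0$ shows that no element of $J$ is an index of domination of $B$. The other indices are indices of domination, because $B\in\cV$. Hence $J(B)=J$, and $B$ is flexible.

By Lemma~\ref{l.conjugacy}, every automorphism in some neighborhood of $B_0$ in $\Aut(\E,T)$ is conjugate to such a $B$. It is therefore flexible, and its set of free indices is $J$. Finally, $\|B_0-A\|=O(\delta)$, and $\delta$ can be taken arbitrarily small. This completes the proof of the Main Theorem.
\end{proof}

\end{document}
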